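\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{subsection}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\go}{\mathfrak}

\title[Simple graded Lie algebras]{Local Lie algebras and simple graded Lie algebras of finite growth in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. We prove that a finitely generated simple $\Z$-graded Lie algebra over $k$, of polynomial or merely subexponential growth, is either finite dimensional or a loop algebra of a finite dimensional simple Lie algebra. This is the modular counterpart of the classification of Kac and Mathieu. It holds for every $p$, and also for Lie superalgebras if $p\neq2$. The main step works in any characteristic: if the grading is infinite in both directions, then the homogeneous components have bounded dimension. Over $\mathbb C$ this reduces the classification of finitely generated simple graded Lie superalgebras of finite growth to the case of growth one. The proof uses local Lie algebras whose part of degree zero is the whole algebra under study.
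\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field, and a graded Lie algebra is a Lie algebra $L=\oplus_{n\in\Z}L_n$ over $k$ with $[L_i,L_j]\subset L_{i+j}$ and $\dim L_n<\infty$. It is {\it simple} if it is not abelian and its only graded ideals are $0$ and $L$. It has {\it finite growth} if $\dim L_n$ is bounded by a polynomial in $|n|$, and {\it subexponential growth} if $\limsup_{|n|\to\infty}(\dim L_n)^{1/|n|}\le1$. Basic examples are the {\it loop algebras}
$$\mathcal L(\go s)=\bigoplus_{n\in\Z}\go s_{\,n\bmod m}\otimes t^n,$$
where $\go s$ is a finite dimensional simple Lie algebra graded by $\Z/m\Z$, $m\ge1$.

In characteristic zero the simple graded Lie algebras of finite growth are known. Kac \cite{Ka1} classified those which are generated by $L_{-1}\oplus L_0\oplus L_1$, under an irreducibility assumption. Mathieu (\cite{Ma1}, \cite{Ma2}, \cite{Ma3}) then proved Kac's conjecture that the complete list consists of the finite dimensional algebras, the loop algebras, the algebras of Cartan type and the Witt algebra. All of them are finitely generated.

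One is led to ask what this classification becomes in characteristic $p$, and for Lie superalgebras. As far as we know, both problems have remained open. In characteristic $p>3$ the finite dimensional simple Lie algebras are classified \cite{PS}. Infinite dimensional modular algebras of slow growth, however, can be very irregular: there are uncountably many positively graded algebras of maximal class \cite{CMN}, and there are self-similar algebras of non-integral growth \cite{Pe}. For complex superalgebras, the case of finite depth is covered by \cite{Ka2} and the contragredient case by \cite{vdL} and \cite{HS}. The case of growth one, that is of bounded components, is the subject of the conjectures of Kac and van de Leur \cite{KL}; see \cite{CLY} for recent work.

Our main result solves the modular problem for finitely generated algebras (Theorem \ref{th-main}):

\medskip
{\it In characteristic $p>0$, a finitely generated simple graded Lie algebra of subexponential growth is finite dimensional or is a loop algebra. The same holds for Lie superalgebras if $p\ne2$.}
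\medskip

No classification theorem enters the proof, and this is why $p=2$ and $p=3$ are allowed. The statement is false without finite generation (Example \ref{ex-witt}).

Our starting point is the paper of Rubenthaler \cite{Ru}, which builds on Kac's theory of local Lie algebras. There a local Lie algebra $V^*\oplus\go g_0\oplus V$ is attached to a representation of a quadratic Lie algebra $\go g_0$, and the vanishing of the component of degree $n$ of the minimal algebra is expressed by an identity $\mathcal P_n=0$ in the local algebra. We take for $\go g_0$ the whole of $L$, and for the two modules the parts of $L$ lying near two distant degrees $n$ and $-n$. For such a local algebra an expression derived from $\mathcal P_2$ cannot vanish, and this forces $L$ to be large near the degree $2n$. Size is measured by the ranks of the bilinear forms $\xi([x,y])$. The use of these ranks to produce growth goes back to Kac and Mathieu, who take for $\xi$ a root (see \cite{Ma3}, Chapters 7 and 8, and \cite{AM}, section 5). We make no use of roots.

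The paper is organized as follows.

Section 2.1 collects elementary properties of simple graded algebras. In section 2.2 we define local data over $L$ and prove two non-vanishing results for them (Propositions \ref{prop-strip} and \ref{prop-square}).

In section 3.1 we attach a local datum to any sequence of degrees. In section 3.2 we show that a large rank in degree $n$ is squared, up to a constant, in degree $2n$ (Proposition \ref{prop-doubling}). Subexponential growth therefore forces the ranks to be bounded.

In section 4 we deduce that the components of $L$ have bounded dimension, unless the grading is bounded on one side (Theorem \ref{th-bounded}). Up to this point the characteristic is arbitrary. In particular, a finitely generated complex simple graded Lie superalgebra of finite growth with unbounded components falls under Kac's classification \cite{Ka2} (Corollary \ref{cor-super}). We do not treat the remaining complex case, that of growth one.

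In section 5 the characteristic is positive. A trace computation shows that an algebra with bounded components is periodic, and the main theorem follows. As an application we extend to characteristic $p$ the $\Z$-graded case of the theorem of Andruskiewitsch and Mathieu \cite{AM} on Noetherian enveloping algebras (Corollary \ref{cor-noeth}).

\section{Simple graded algebras and local algebras}

From now on {\it algebra} means Lie algebra or, if $\operatorname{char}k\ne2$, Lie superalgebra. The words {\it homogeneous} and {\it graded} refer to both the degree and the parity. The parity of $x$ is denoted $|x|$, and $\pm$ stands for a sign which depends only on parities. A reader interested only in Lie algebras may take all elements to be even.

\subsection{First properties}\hfill

Let $L$ be a finitely generated simple graded algebra. Set $L_{[a,b]}=\oplus_{a\le n\le b}L_n$, $L^+=\oplus_{n>0}L_n$ and $L^-=\oplus_{n<0}L_n$. We fix an integer $d\ge1$ such that $L_{[-d,d]}$ generates $L$. Let $U=\oplus U_n$ be the enveloping algebra. Both $L$ and its graded dual $L^*=\oplus L_n^*$ are simple graded $U$-modules. The {\it centroid} $\mathcal C$ is the span of the homogeneous linear maps $L\to L$ which supercommute with $\ad L$.

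The following facts are classical.

\begin{lemma}\label{lem-centroid}\hfill

{\rm 1)} A nonzero homogeneous element of $\mathcal C$ is bijective and even.

{\rm 2)} If $L_i\neq0$, any homogeneous bijection $L_i\to L_j$ which supercommutes with $U_0$ extends to a homogeneous element of $\mathcal C$.

{\rm 3)} Every linear map $L_i\to L_j$ is induced by an element of $U_{j-i}$. Hence $L_K=K\otimes L$ is simple for every field extension $K$ of $k$.
\end{lemma}

\begin{proof}
1) The kernel and the image of such an element $\theta$ are graded ideals, so $\theta$ is bijective. If $\theta$ is odd, then $\theta[x,y]=[\theta x,y]=(-1)^{|x|}[x,\theta y]$. Computing $\theta^2[x,y]$ in the two possible orders gives opposite results. Thus $\theta^2=0$, which is impossible.

2) Let $M$ be the module $L$ with degree and parity shifted so that the given map becomes an even isomorphism of $U_0$-modules $L_i\to M_i$. Its graph generates a graded submodule of $L\oplus M$ whose component of degree $i$ is the graph itself. This submodule contains neither $L$ nor $M$. As both are simple, it is the graph of an isomorphism.

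3) A nonzero component $L_i$ is a simple $U_0$-supermodule, and by 1) and 2) it has no odd automorphism. By Burnside's theorem, in its version for superalgebras, $U_0$ maps onto $\End(L_i)$. If $L_i$ and $L_j$ are nonzero, the image of $U_{j-i}$ in $\Hom(L_i,L_j)$ is a nonzero $\End(L_j)$-$\End(L_i)$-subbimodule, so it is everything.
\end{proof}

\begin{definition}
We say that $L$ is {\rm one-sided} if $L^+$ or $L^-$ is finite dimensional, and {\rm two-sided} otherwise.
\end{definition}

\begin{lemma}\label{lem-two-sided}
Suppose that $L$ is two-sided. The following statements hold, as well as those obtained by reversing the grading.

{\rm 1)} $L^+$ is generated by $L_{[1,d]}$.

{\rm 2)} No nonzero homogeneous element commutes with $L_{[1,d]}$.

{\rm 3)} $L_n=\sum_{s=1}^d[L_s,L_{n-s}]$ for all $n\in\Z$. In particular $L$ does not have $d$ consecutive zero components.

{\rm 4)} No nonzero homogeneous element commutes with $L_n$ for all large $n$.
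\end{lemma}

\begin{proof}
1) This is Lemma 18 of \cite{Ma2}; we recall the argument. Let $A^+$ and $A^-$ be the subalgebras generated by $L_{[1,d]}$ and $L_{[-d,-1]}$. The space $L_{[-d,0]}+A^+$ contains $L_{[-d,d]}$ and is stable under $L_{[1,d]}$. Hence it contains $[A^+,L_{[-d,d]}]$. With the symmetric statement, this shows that $A^-+L_0+A^+$ is stable under the generators. It contains them, so it equals $L$.

2) Such an element would be killed by $L^+$. It would therefore generate a submodule whose degrees are bounded above.

3) The argument of 2) also applies to $L^*$, and a linear form on $L_n$ which vanishes on the right hand side is killed by $L_{[1,d]}$.

4) These elements span a graded ideal. If it were $L$, then $L_{[1,d]}$ would commute with $L_n$ for all large $n$, contrary to 2).
\end{proof}

\subsection{Local data over $L$}\hfill

{\it Until the end of section 4.1 we suppose that $L$ is two-sided.}

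A local algebra $V'\oplus\go g_0\oplus V$ amounts to two $\go g_0$-modules and an equivariant bracket $V\otimes V'\to\go g_0$. In any algebra containing it, $V'$ acts on $[V,V]$ through the polynomial $\mathcal P_2$ of \cite{Ru}, section 2.2:
$$[y,[x,z]]=[[y,x],z]+(-1)^{|x||y|}[x,[y,z]].$$
Suppose that $x,y,z,w$ are homogeneous and that $[x,w]=[z,y]=0$. Using this identity for $y$ and for $w$ we obtain
\begin{equation}\label{eq-square}
(-1)^{|y||z|}[[x,z],[y,w]]=[[[x,y],z],w]+(-1)^{(|x|+|y|)(|z|+|w|)}[[[z,w],x],y].
\end{equation}
The right hand side depends only on $x\otimes y$ and $z\otimes w$. We now take $\go g_0=L$, and keep from $V$ and $V'$ only the properties of their tensor product.

\begin{definition}\label{def-datum}
Let $K$ be a field extension of $k$. A {\rm local datum} over $L_K$ consists of a $K$-superspace $E=\oplus_{i,j\in\Z}E_{i,j}$, two supercommuting representations $\lambda,\mu$ of $L_K$ on $E$, and an even linear map $\pi:E\to L_K$, such that:

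{\rm a)} $\lambda(L_s)E_{i,j}\subset E_{i+s,j}$, $\mu(L_s)E_{i,j}\subset E_{i,j+s}$ and $\pi(E_{i,j})\subset K\otimes L_{i+j}$;

{\rm b)} $\pi(\lambda(g)\sigma)+\pi(\mu(g)\sigma)=[g,\pi(\sigma)]$ for $g\in L$ and $\sigma\in E$;

{\rm c)} for $\epsilon=1$ and for $\epsilon=-1$,
$$E_{i,j}=\sum_{s=1}^d\lambda(L_{\epsilon s})E_{i-\epsilon s,j}=\sum_{s=1}^d\mu(L_{\epsilon s})E_{i,j-\epsilon s}.$$
\end{definition}

\begin{example}\label{ex-adjoint}
Take $K=k$ and $E_{i,j}=L_i\otimes L_j$, with
$$\lambda(g)(x\otimes y)=[g,x]\otimes y,\qquad\mu(g)(x\otimes y)=(-1)^{|g||x|}x\otimes[g,y],$$
and $\pi(x\otimes y)=[x,y]$. Condition c) is Lemma \ref{lem-two-sided} 3).
\end{example}

\begin{prop}\label{prop-strip}
Let $(E,\lambda,\mu,\pi)$ be a local datum and let $i_0,e_0\in\Z$. If $\pi(E_{i,e-i})=0$ whenever $|i-i_0|\le d$ and $|e-e_0|\le d$, then $\pi=0$.
\end{prop}

\begin{proof}
Denote by $Z(i,e)$ the statement $\pi(E_{i,e-i})=0$. Suppose that it holds for $m-d\le i<m$ and $|e-e_0|\le d$. We prove $Z(m,e)$ for the same values of $e$. Below, $1\le s\le d$.

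Let $e_0\le e\le e_0+d$. By c), $E_{m,e-m}$ is spanned by elements $\lambda(g)\sigma$ with $g\in L_s$ and $\sigma\in E_{m-s,e-m}$. We have $\pi(\sigma)=0$ by $Z(m-s,e-s)$, and $\pi(\mu(g)\sigma)=0$ by $Z(m-s,e)$. Hence b) gives $Z(m,e)$.

For $e_0-d\le e<e_0$ we use descending induction on $e$. The space $E_{m,e-m}$ is spanned by elements $\mu(g)\sigma$ with $g\in L_{-s}$ and $\sigma\in E_{m,e+s-m}$. We have $\pi(\sigma)=0$ by $Z(m,e+s)$, and $\pi(\lambda(g)\sigma)=0$ by $Z(m-s,e)$. Again b) gives $Z(m,e)$.

By induction, and by the same argument with the grading reversed, $Z(i,e)$ holds for all $i\in\Z$ and $|e-e_0|\le d$. Thus the graded ideal $\pi(E)$ of $L_K$ has $2d+1$ consecutive zero components. By Lemma \ref{lem-two-sided} 3) it is proper, hence zero.
\end{proof}

\begin{cor}\label{cor-D}
There is an integer $D\ge1$ with the following property. For every nonzero homogeneous $h\in L_{[1,d]}$ and all $i_0,e_0\in\Z$, there are homogeneous $z,w\in L$ such that
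$$[z,[h,w]]\ne0,\qquad|\deg w-i_0|\le D,\qquad|\deg z+\deg w-e_0|\le D.$$
\end{cor}

\begin{proof}
Apply Proposition \ref{prop-strip} to Example \ref{ex-adjoint}, and then use Lemma \ref{lem-two-sided} 3). We get homogeneous $a\in L_{[1,d]}$, $z$ and $w$ with $[z,[a,w]]\ne0$, the two inequalities holding with $2d$ in place of $D$.

By Lemma \ref{lem-centroid} 3) there is an integer $\ell$, independent of $h$ and $a$, such that $a$ is a linear combination of elements $(\ad g_1)\cdots(\ad g_m)h$ with $m\le\ell$ and $g_i\in L_{[-d,d]}$ homogeneous. We may suppose that $a$ is one of these elements. Now $[z,[[g,b],w]]$ is a linear combination of
$$[g,[z,[b,w]]],\qquad[[g,z],[b,w]],\qquad[z,[b,[g,w]]].$$
We can therefore remove the $g_i$ one after the other, changing $\deg z$ or $\deg w$ by at most $d$ each time. Take $D=(\ell+2)d$.
\end{proof}

For a local datum and homogeneous $\sigma,\tau\in E$, the right hand side of \eqref{eq-square} becomes
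$$\Theta(\sigma,\tau)=\pi\big(\lambda(\pi\sigma)\tau\big)+(-1)^{|\sigma||\tau|}\pi\big(\lambda(\pi\tau)\sigma\big).$$

\begin{prop}\label{prop-square}
If $\pi\ne0$, then $\Theta\neq0$.
\end{prop}

\begin{proof}
All identities in this proof are multilinear. We write them for even elements; in general one inserts the Koszul signs. An expression is called skew in two variables if exchanging them multiplies it by $-1$.

Suppose that $\pi\ne0$ and $\Theta=0$. Since $L_K$ is simple, $\pi$ is surjective. If $\pi\tau=0$, the equation $\Theta=0$ gives $\pi(\lambda(a)\tau)=0$ for all $a\in L_K$. Thus $\ker\pi$ is stable under $\lambda$, and by b) under $\mu$. Hence $\lambda$ and $\mu$ induce commuting representations of $L_K$ on itself, with $\lambda+\mu=\ad$. By c) we have
$$\lambda(L_K)L_K=\mu(L_K)L_K=L_K.$$
The equation $\Theta=0$ now reads $\lambda(a)b=-\lambda(b)a$, and it follows that $\mu(a)b=-\mu(b)a$.

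The expression $f(a,b,c)=\lambda(a)\mu(b)c=\mu(b)\lambda(a)c$ is skew in $(b,c)$ and in $(a,c)$. It is therefore skew in $(a,b)$. Consequently
$$\mu(b)\mu(c)\lambda(a)v=f(a,b,\mu(c)v)=\mu(b)f(a,c,v)$$
is skew in $(a,b)$ and in $(a,c)$, hence in $(b,c)$. As the elements $\lambda(a)v$ span $L_K$, the operators $\mu(b)$ anticommute with each other. Then $\mu(a)$ commutes with $\mu(b)\mu(c)$, so that $\mu([a,[b,c]])=0$. Since $L_K=[L_K,L_K]$ we get $\mu=0$, a contradiction.
\end{proof}

\section{The ranks of the forms $\xi([x,y])$}

For $\xi\in L_e^*$ and $n\in\Z$, let $\rk(\xi,n)$ be the rank of the bilinear form $\beta_\xi(x,y)=\xi([x,y])$ on $L_n\times L_{e-n}$. Set
$$r(n)=\max\{\rk(\xi,i)\ :\ \xi\in L_e^*,\ |e|\le d,\ |i-n|\le d\}.$$

\subsection{The local datum attached to a sequence of degrees}\hfill

Fix a non-principal ultrafilter $\omega$ on the positive integers, and let $K$ be the corresponding ultrapower of $k$. The words ``almost all'' and the symbol $\lim$ refer to $\omega$, and limits are taken in $[0,\infty]$.

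Let $(n_\nu)$ be a sequence of integers and $(\rho_\nu)$ a sequence of positive numbers. For $i,j\in\Z$ consider the sequences $(\beta_\nu)$, where $\beta_\nu$ is a bilinear form on $L_{n_\nu+i}\times L_{-n_\nu+j}$. Call such a sequence {\it negligible} if $\lim(\rk\beta_\nu)/\rho_\nu=0$. The sequences modulo the negligible ones form a $K$-vector space $F_{i,j}$. Define
$$E_{i,j}=\Hom_K(F_{i,j},K).$$

The operators $\lambda(g)$ and $\mu(g)$ of Example \ref{ex-adjoint}, for homogeneous $g$, are tensor products of two linear maps, and so is the parity operator. Composition with them does not increase the rank of a bilinear form. They therefore act on $\oplus F_{i,j}$, and by transposition on $E=\oplus E_{i,j}$. Let $\pi:E_{i,j}\to K\otimes L_{i+j}$ be the transpose of the map $K\otimes L_{i+j}^*\to F_{i,j}$ which sends $\xi$ to the class of $\beta_\xi$.

\begin{lemma}\label{lem-infinity}
$(E,\lambda,\mu,\pi)$ is a local datum over $L_K$, and the following conditions are equivalent:

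{\rm 1)} $\pi\ne0$;

{\rm 2)} $\lim\rk(\xi,n_\nu+i)/\rho_\nu>0$ for some $i,e\in\Z$ and some $\xi\in L_e^*$;

{\rm 3)} $\lim r(n_\nu)/\rho_\nu>0$.
\end{lemma}

\begin{proof}
The commutation relations and conditions a), b) are inherited from Example \ref{ex-adjoint} by double transposition. Let $g$ run over a homogeneous basis of $L_{[1,d]}$. By Lemma \ref{lem-two-sided} 3), the rank of a form $\beta$ is at most the sum of the ranks of the forms $\beta\circ\lambda(g)$. Hence the map $F_{i,j}\to\oplus_gF_{i-\deg g,j}$ is injective, and its transpose is surjective. This is one of the four equalities in c), and the others are proved in the same way.

By definition $\pi(E_{i,e-i})=0$ if and only if $\lim\rk(\xi,n_\nu+i)/\rho_\nu=0$ for all $\xi$ in a basis of $L_e^*$. This gives the equivalence of 1) and 2). With Proposition \ref{prop-strip} and the subadditivity of the rank, it also gives the equivalence of 1) and 3).
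\end{proof}

\subsection{Doubling the degree}\hfill

\begin{prop}\label{prop-doubling}
There is a constant $C\ge1$ such that $r(2n)\ge r(n)^2/C$ whenever $r(n)\ge C$.
\end{prop}

\begin{proof}
Otherwise there are integers $n_\nu$ such that $\rho_\nu=r(n_\nu)\ge\nu$ and $r(2n_\nu)<\rho_\nu^2/\nu$. Consider the local datum attached to $(n_\nu)$ and $(\rho_\nu)$. We drop the index $\nu$ from the notation.

By Lemma \ref{lem-infinity} and Proposition \ref{prop-square} there are homogeneous $\sigma\in E_{i,j}$, $\tau\in E_{i',j'}$ and $\xi\in L^*_{i+j+i'+j'}$ with $\xi(\Theta(\sigma,\tau))\ne0$. Set
$$V=L_{n+i},\quad V'=L_{-n+j},\quad W=L_{n+i'},\quad W'=L_{-n+j'}.$$
Let $T(x,y,z,w)$ be the multilinear form on $V\times V'\times W\times W'$ obtained by applying $\xi$ to the right hand side of \eqref{eq-square}. Expanding $[x,y]$ and $[z,w]$ in fixed homogeneous bases of $L_{i+j}$ and $L_{i'+j'}$, we can write
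$$T(x,y,z,w)=\sum_{t=1}^mA_t(x,y)B_t(z,w),$$
with $m$ independent of $\nu$. The class of $\sum A_t\otimes B_t$ in $F_{i,j}\otimes_KF_{i',j'}$ takes the value $\xi(\Theta(\sigma,\tau))$ on $\sigma\otimes\tau$, so it is nonzero. It remains nonzero if we replace each of $V,V',W,W'$ by a suitably chosen one of its even and odd parts, and we do so.

Changing the $A_t$ by a matrix in $GL_m(K)$, and the $B_t$ by its inverse transpose, we may assume the following: the classes of $A_1,\dots,A_s$ are linearly independent, $A_t$ is negligible for $t>s$, and $B_1$ is not negligible. For each $\nu$ choose a nontrivial $k$-linear combination of $A_1,\dots,A_s$ of minimal rank. These choices define a nontrivial $K$-linear combination, which is not negligible. Hence there is $\varepsilon>0$ such that, for almost all $\nu$:

-- the form $B_1$, and every nontrivial $k$-linear combination of $A_1,\dots,A_s$, has rank at least $\varepsilon\rho$;

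-- we have $\sum_{t>s}\rk A_t\le\varepsilon\rho/2$ and $\varepsilon\rho\ge4s$.

\noindent Fix such a $\nu$. Set $b=\dim L_{i+j'}+\dim L_{i'+j}$ and $N=\lfloor\varepsilon\rho/(8s+8b)\rfloor$.

We construct $x_1,\dots,x_N\in V$ and $y_1,\dots,y_N\in V'$ such that
\begin{equation}\label{eq-diagonal}
A_t(x_\alpha,y_\gamma)=\delta_{t,1}\delta_{\alpha,\gamma}\qquad(1\le t\le m).
\end{equation}
Suppose that $x_\gamma,y_\gamma$ have been chosen for $\gamma<\alpha$. Let $V_\alpha\subset V$ be defined by $A_t(x,V')=0$ for $t>s$, and $A_t(x,y_\gamma)=0$ for $t\le s$, $\gamma<\alpha$. Let $V'_\alpha\subset V'$ be defined by $A_t(x_\gamma,y)=0$ for $t\le s$, $\gamma<\alpha$. The sum of their codimensions is at most $\varepsilon\rho/2+2sN\le3\varepsilon\rho/4$. So every nontrivial combination of $A_1,\dots,A_s$ has rank at least $s$ on $V_\alpha\times V'_\alpha$. The left kernels of these combinations have codimension at least $s$ in $V_\alpha$ and are parametrized by a projective space of dimension $s-1$. They cannot cover $V_\alpha$. For $x_\alpha$ outside their union, the linear forms $A_t(x_\alpha,\cdot)$, $t\le s$, are independent on $V'_\alpha$, and we can choose $y_\alpha\in V'_\alpha$ as required.

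Let $W_0\subset W$ be the centralizer of the $y_\alpha$, and $W'_0\subset W'$ the centralizer of the $x_\alpha$. Since $[W,V']\subset L_{i'+j}$ and $[V,W']\subset L_{i+j'}$, the sum of their codimensions is at most $bN$. Hence $B_1$ has rank at least $\varepsilon\rho/2$ on $W_0\times W'_0$. For $z\in W_0$ and $w\in W_0'$, equations \eqref{eq-square} and \eqref{eq-diagonal} give
$$\xi\big([[x_\alpha,z],[y_\gamma,w]]\big)=\pm\,\delta_{\alpha,\gamma}B_1(z,w).$$
Therefore $\rk(\xi,2n+i+i')\ge N\varepsilon\rho/2$ for almost all $\nu$. Lemma \ref{lem-infinity}, applied to the sequences $(2n_\nu)$ and $(\rho_\nu^2)$, gives $\lim r(2n_\nu)/\rho_\nu^2>0$. This contradicts the choice of the $n_\nu$.
\end{proof}

\begin{cor}\label{cor-rank}
Suppose that $L$ has subexponential growth. For each $e\in\Z$ there is a constant $R_e$ such that, for all $n$, the centralizer of $L_{e-n}$ in $L_n$ has codimension at most $R_e$.
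\end{cor}

\begin{proof}
If $r(n)\ge2C$ for some $n$, then $r(2^jn)\ge C\,2^{2^j}$ for all $j\geq0$. As $r(m)\le\dim L_{[m-d,m+d]}$, this contradicts the growth assumption. Hence $r$ is bounded.

Let $\xi\in L_e^*$. If $\rho_\nu=\rk(\xi,n_\nu)$ tended to infinity for some sequence $(n_\nu)$, condition 2) of Lemma \ref{lem-infinity} would hold and condition 3) would fail. So $\rk(\xi,n)$ is bounded in $n$. It remains to sum over a basis of $L_e^*$.
\end{proof}

\section{The dimensions of the homogeneous components}

\subsection{Elements which commute with many components}\hfill

\begin{definition}
Let $\kappa\ge0$ and $c\ge1$ be integers. A homogeneous element $x\in L_n$ is {\rm of type} $(\kappa,c)$ if $[x,L_{e-n}]=0$ for $-\kappa\le e<c$, and $[x,L_{c-n}]\ne0$.
\end{definition}

\begin{lemma}\label{lem-type}
Suppose that $L$ has subexponential growth and that $\dim L_n$ is unbounded. Then for all $N\geq 1$ and $\kappa\geq 0$ there are $c\in[1,d]$ and elements $x_1,\dots,x_N$ of type $(\kappa,c)$ whose degrees satisfy $m_1<m_2<\dots<m_N\le m_1+dN$.
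\end{lemma}

\begin{proof}
Set $\kappa'=\kappa+dN$. By Corollary \ref{cor-rank}, the conditions $[x,L_{e-n}]=0$ for $-\kappa'\le e\le0$ define a subspace of $L_n$ of bounded codimension. For some $n$ this subspace contains a nonzero homogeneous element $x$. By Lemma \ref{lem-two-sided} 4), $x$ is of type $(\kappa',c)$ for some $c\ge1$.

We modify $x$ by means of the identity
\begin{equation}\label{eq-jacobi}
[[g,x],y]=[g,[x,y]]\pm[x,[g,y]].
\end{equation}
Denote by $e$ the degree of its terms, so that $[x,y]$ has degree $e-\deg g$.

Suppose that $c>d$. Choose a homogeneous $y_0$ with $0\ne[x,y_0]\in L_c$. By Lemma \ref{lem-two-sided} 2) there is a homogeneous $g\in L_{-s}$, $1\le s\le d$, with $[g,[x,y_0]]\ne0$. Both terms on the right of \eqref{eq-jacobi} vanish if $-\kappa'\le e<c-s$. For $y=y_0$ we have $e=c-s$, and only the second term vanishes. So $[g,x]$ is of type $(\kappa',c-s)$. Repeating this step, we may assume that $c\le d$.

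Next, by Lemma \ref{lem-two-sided} 3) there are homogeneous $g\in L_s$, $1\le s\le d$, and $y_0$ with $0\ne[x,[g,y_0]]\in L_c$. For this $g$, the first term on the right of \eqref{eq-jacobi} vanishes if $-\kappa'+d\le e\le c$, and the second vanishes if $-\kappa'\le e<c$. So $[g,x]$ is of type $(\kappa'-d,c)$, and its degree exceeds that of $x$ by $s$. We take $x_1=x$ and apply this second step $N-1$ times.
\end{proof}

\subsection{The alternative}\hfill

\begin{theorem}\label{th-bounded}
Let $L$ be a finitely generated simple graded Lie algebra or superalgebra of subexponential growth. Then either $L$ is one-sided, or the dimensions of its homogeneous components are bounded.
\end{theorem}

\begin{proof}
Suppose that $L$ is two-sided and that $\dim L_n$ is unbounded. Let $D$ be as in Corollary \ref{cor-D}. Fix $N$, set $\kappa=2dN+2D$, and take $c$ and $x_1,\dots,x_N$ as in Lemma \ref{lem-type}. Choose homogeneous $y_i$ with $0\ne h_i=[x_i,y_i]\in L_c$. By Corollary \ref{cor-D} there are homogeneous $z_i,w_i$ such that $[z_i,[h_i,w_i]]\ne0$ and
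$$-2D\le\deg w_i-m_i+2m_N\le0,\qquad-2D-1\le\deg z_i+\deg w_i\le-1.$$
For $i<j$ the degree of $[x_i,y_j]$ lies in $[c-dN,c-1]$. For all $i,j$ the degree of $[x_i,w_j]$ lies in $[-\kappa,0]$. Since $x_i$ is of type $(\kappa,c)$, we get
\begin{equation}\label{eq-triangular}
[x_i,y_j]=0\ \text{ for }i<j,\qquad[x_i,w_j]=0\ \text{ for all }i,j.
\end{equation}

Set $X_i=[x_i,z_i]$ and $Y_i=[y_i,w_i]$. Then
$$\deg Y_i\in[c-2m_N-2D,\ c-2m_N],\qquad\deg X_i+\deg Y_i\in[c-2D-1,\ c-1].$$
Hence there are integers $n,e$ and a set $I$ of at least $N/(2D+1)^2$ indices such that $X_i\in L_n$ and $Y_i\in L_{e-n}$ for all $i\in I$. Here $-2D\le e<c\le d$.

For $i,j\in I$ we have
$$[X_i,Y_j]=[x_i,[z_i,Y_j]]\pm[z_i,[x_i,Y_j]].$$
The first term is zero, because its degree $e$ satisfies $-\kappa\le e<c$. By \eqref{eq-triangular}, $[x_i,Y_j]=[[x_i,y_j],w_j]$. It follows that
$$[X_i,Y_j]=0\ \text{ for }i<j,\qquad[X_j,Y_j]=\pm[z_j,[h_j,w_j]]\ne0.$$
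A nontrivial linear combination of the $X_i$, $i\in I$, therefore fails to commute with $Y_j$, where $j$ is the largest index occurring in it. So the $X_i$ are linearly independent modulo the centralizer of $L_{e-n}$. By Corollary \ref{cor-rank},
$$N\le(2D+1)^2\max_{-2D\le e<d}R_e.$$
The right hand side does not depend on $N$, and we have a contradiction.
\end{proof}

For complex Lie algebras of finite growth, the conclusion of Theorem \ref{th-bounded} can be read off Mathieu's list. For complex superalgebras it has the following consequence. Recall that the infinite dimensional simple linearly compact Lie superalgebras are algebras of formal vector fields, and that their classification is the object of \cite{Ka2}.

\begin{cor}\label{cor-super}
Let $L$ be a finitely generated complex simple graded Lie superalgebra of finite growth whose components have unbounded dimension. Then, up to reversing the grading, $L_n=0$ for $n\ll0$, and $\prod_nL_n$ is a simple linearly compact Lie superalgebra.
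\end{cor}

\begin{proof}
The first assertion is Theorem \ref{th-bounded}, and it shows that the bracket extends continuously to $\prod_nL_n$. The terms of lowest degree of the elements of a nonzero closed ideal span a nonzero graded ideal of $L$, that is $L$ itself. So the closed ideal is dense, and it equals $\prod_nL_n$.
\end{proof}

\section{The classification in positive characteristic}

In this section $k$ has characteristic $p>0$. In sections 5.1 and 5.2, $L$ is a finitely generated simple graded algebra, with $d$ and $U$ as before.

\subsection{One-sided algebras}\hfill

\begin{prop}\label{prop-one-sided}
If $L$ is one-sided, then it is finite dimensional.
\end{prop}

\begin{proof}
We may suppose that $\dim L^-<\infty$. Let $L_q$ be the nonzero component of lowest degree. The subspace $L_q^*$ of $L^*$ is stable under $L_0$ and killed by $L^+$, so $L^*=U(L^-)L_q^*$. If $f\in L^-$ is homogeneous and even, then $(\ad f)^{p^m}$ is a derivation. For large $m$ it vanishes on $L_{[-d,d]}$, hence on $L$. The algebra $U(L^-)$ is spanned by the ordered monomials in a homogeneous basis of $L^-$ in which the odd elements have exponent at most $1$. Only finitely many of these monomials act nontrivially on $L^*$.
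\end{proof}

\subsection{Traces and periodicity}\hfill

For $u\in U_0$ and $j\in\Z$, let $t_u(j)\in k$ be the supertrace of $u$ on $L_j$. The recursion in the next proof is of the same kind as Zhu's recursion for traces of vertex operators \cite{Zh}.

\begin{lemma}\label{lem-trace}
For each $u\in U_0$ the function $t_u$ takes finitely many values.
\end{lemma}

\begin{proof}
Suppose first that $u\in U(L_0)$. The derivations of $L$ of degree $0$ form a finite dimensional space, because $L$ is finitely generated. For even $x\in L_0$, this space contains all the $(\ad x)^{p^m}$, so $\ad x$ is annihilated by a nonzero polynomial. Using ordered monomials as above, we see that the image of $U(L_0)$ in $\End(L)$ is finite dimensional. It has finitely many simple supermodules, and $t_u(j)$ is an integral combination of the supertraces of $u$ on them. As $p>0$, there are finitely many such combinations.

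In general we may suppose that $u$ is a product of $m$ homogeneous elements of $L$, not all of degree $0$, and argue by induction on $m$. Up to sign and modulo shorter products, $u=xv$ with $x\in L_n$ and $n\ne0$. Set $\epsilon=(-1)^{|x||v|}$. Then $u'=xv-\epsilon vx$ is a combination of shorter products. By the symmetry of the supertrace,
$$t_u(j)=\epsilon\,t_{vx}(j-n)=t_u(j-n)-t_{u'}(j-n).$$
So the values of $t_u$ lie in the additive subgroup of $k$ generated by $t_u(1),\dots,t_u(|n|)$ and the values of $t_{u'}$. This subgroup is finitely generated, hence finite.
\end{proof}

The next lemma shows that the $U_0$-module $L_j$ is determined by a local part of the adjoint representation, namely $L_{[j-d,j+d]}$. Fix a homogeneous basis $\mathcal B$ of $L_{[-d,d]}$. Call a word $g_m\cdots g_1$ in $\mathcal B$ {\it local} if it has degree $0$ and $|\deg(g_i\cdots g_1)|\le d$ for all $i$.

\begin{lemma}\label{lem-words}
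$U_0$ is spanned by the local words.
\end{lemma}

\begin{proof}
We use induction on the length of a word of degree $0$. Divide its letters into two classes: those of positive degree, and the others. The bracket of two letters of different classes lies in $L_{[-d,d]}$. So, up to sign and modulo shorter words, we may interleave the two classes as we like, keeping the order inside each class.

Build the new word from the right. If the current degree is positive, take the next letter from the second class. Otherwise take it from the first class; if that class is exhausted, the current degree and the degrees of all remaining letters are $0$, and we append these letters. The resulting word is local.
\end{proof}

\begin{prop}\label{prop-periodic}
Suppose that $L$ is infinite dimensional and that $\dim L_n$ is bounded. Then the centroid $\mathcal C$ contains a nonzero homogeneous element of nonzero degree.
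\end{prop}

\begin{proof}
There is an infinite set $J$ of integers $j$ with $L_j\ne0$, on which the even and odd dimensions of $L_{j+i}$ are constant for each $|i|\le d$. Choose homogeneous bases of all components. For $j\in J$, the matrices of the maps
$$\ad g:L_{j+i}\to L_{j+i+\deg g}\qquad(g\in\mathcal B,\ |i|\le d,\ |i+\deg g|\le d)$$
define a point $a_j$ of an affine space $X$ which does not depend on $j$. For each local word $u$ there is a polynomial $f_u$ on $X$ such that $t_u(j)=f_u(a_j)$ for all $j\in J$.

By Hilbert's basis theorem, finitely many of the polynomials $f_u(a)-f_u(a')$ on $X\times X$ generate the same ideal as all of them. By Lemma \ref{lem-trace} there are $j\ne j'$ in $J$ such that these finitely many polynomials vanish at $(a_j,a_{j'})$. By Lemma \ref{lem-words}, $t_u(j)=t_u(j')$ for all $u\in U_0$.

The map $U_0\to\End(L_j)$ is surjective by Lemma \ref{lem-centroid} 3). Since the supertrace form on $\End(L_j)$ is nondegenerate, its kernel is the set of $u$ such that $t_{uv}(j)=0$ for all $v\in U_0$. The same holds for $j'$. Hence $L_j$ and $L_{j'}$ are simple supermodules over the same matrix superalgebra, and they are isomorphic up to a change of parity. We conclude by Lemma \ref{lem-centroid} 2).
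\end{proof}

\subsection{The main theorem}\hfill

Loop algebras of superalgebras are defined as in the Introduction. The integer $m$ in that definition is allowed to be divisible by $p$.

\begin{theorem}\label{th-main}
Let $k$ be algebraically closed of characteristic $p>0$. Let $L$ be a graded Lie algebra over $k$ or, if $p\ne2$, a graded Lie superalgebra. The following conditions are equivalent:

{\rm 1)} $L$ is simple, finitely generated and of subexponential growth.

{\rm 2)} $L$ is a finite dimensional simple algebra with a $\Z$-grading, or $L\simeq\mathcal L(\go s)$ for a finite dimensional simple algebra $\go s$ with a $\Z/m\Z$-grading.

\noindent In {\rm 2)} the finite dimensional algebras are simple as ungraded Lie $($super$)$algebras.
\end{theorem}

\begin{proof}
$1)\Longrightarrow2)$. By Lemma \ref{lem-centroid}, the nonzero homogeneous elements of $\mathcal C$ are even and invertible, and those of degree $0$ are scalars. If $L$ is finite dimensional, then $\mathcal C=k$. By the graded Jacobson density theorem $U$ maps onto $\End(L)$, so $L$ is simple as an ungraded algebra.

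Suppose that $L$ is infinite dimensional. It is two-sided by Proposition \ref{prop-one-sided}, so its components have bounded dimension by Theorem \ref{th-bounded}. By Proposition \ref{prop-periodic}, $\mathcal C=k[\theta,\theta^{-1}]$ with $\theta$ of some degree $m>0$. Then $L$ is a free $\mathcal C$-module of finite rank. The quotient $\go s=L/(\theta-1)L$ is a nonzero finite dimensional perfect algebra graded by $\Z/m\Z$. The maps $L_n\to\go s_{\,n\bmod m}$ are bijective and define an isomorphism $L\simeq\mathcal L(\go s)$. By the density theorem $U$ maps onto $\End_{\mathcal C}(L)$, hence onto $\End_k(\go s)$. Therefore $\go s$ is simple.

$2)\Longrightarrow1)$. Only $L=\mathcal L(\go s)$ needs an argument. Its components have dimension at most $\dim\go s$. As $\go s=[\go s,\go s]$, it is generated by $L_{[-m,m]}$. As $\go s$ is simple, the identity of $\go s$ is a linear combination of nonempty products of operators $\ad x$, with homogeneous $x$ whose degrees add up to $0$ in $\Z/m\Z$. We can lift the factors to $L$ so that each product has degree $m$, or so that each has degree $-m$. Thus every graded ideal of $L$ is stable under $t^{m}$ and $t^{-m}$. It then comes from an ideal of $\go s$, and it is $0$ or $L$.
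\end{proof}

\begin{rem}
For $p>3$, every finite dimensional simple Lie algebra over $k$ is of classical, Cartan or Melikyan type \cite{PS}. In that case Theorem \ref{th-main} says that the graded algebras of these three types, and their loop algebras, are the only finitely generated simple graded Lie algebras of finite growth.
\end{rem}

\begin{example}\label{ex-witt}
Let $p>2$. The Witt algebra $k[t,t^{-1}]\frac{d}{dt}$ is no longer a separate case. Multiplication by $t^p$ lies in its centroid, and it is a loop algebra of the simple Witt algebra of dimension $p$, with $m=p$.

On the other hand, consider the Lie algebra with basis $x^{(n)}\frac{d}{dx}$, $n\ge0$, where the $x^{(n)}$ are divided powers and $\deg x=1$. It is an increasing union of simple Zassenhaus algebras, so it is simple. Its components have dimension at most $1$, and it is one-sided and infinite dimensional. Hence finite generation cannot be omitted from Theorem \ref{th-main}.
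\end{example}

\begin{example}
Let $(\go g_0,B_0)$ be a nonzero quadratic Lie algebra over $k$, and let $V$ be a faithful irreducible finite dimensional $\go g_0$-module. The construction of \cite{Ru}, section 3, makes sense over $k$ and gives a minimal algebra $L=\go g_{min}(\Gamma(\go g_0,B_0,V))$. A nonzero graded ideal of $L$ meets the local part, so it contains $V$ or $V^*$. Faithfulness gives $[V,V^*]=\go g_0$, so the ideal is $L$. By Theorem \ref{th-main}, if $L$ has subexponential growth, then it is finite dimensional or a loop algebra.
\end{example}

Sierra and Walton \cite{SW} conjectured that the enveloping algebra of an infinite dimensional Lie algebra is never Noetherian. For simple graded Lie algebras of characteristic zero this is proved in \cite{AM}. Several families in characteristic $p$ are treated in \cite{ST}. In the next statement we assume nothing about growth or generators.

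\begin{cor}\label{cor-noeth}
Let $L$ be an infinite dimensional simple graded Lie algebra over an algebraically closed field of characteristic $p>0$. Then $U(L)$ is not Noetherian.
\end{cor}

\begin{proof}
Suppose that $U(L)$ is Noetherian. For every subalgebra $\go m$, $U(L)$ is free over $U(\go m)$. It follows that $U(\go m)$ is Noetherian and that $\go m$ is finitely generated. In particular $L$ is finitely generated. By a theorem of Stephenson and Zhang \cite{SZ}, a Noetherian algebra $A=\oplus_{n\ge0}A_n$ with finite dimensional components satisfies $\limsup(\dim A_n)^{1/n}\le1$. Applying this to $U(L^+)$ and $U(L^-)$, we see that $L$ has subexponential growth. By Theorem \ref{th-main}, $L$ is a loop algebra. For a nonzero homogeneous $x\in L$, the subspace $k[t^m]x$ is then an infinite dimensional abelian subalgebra. It is not finitely generated, a contradiction.
\end{proof}

\end{document}
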